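# Weisfeiler-Leman Refinement in Subcubic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The 2-dimensional Weisfeiler-Leman algorithm (WL, for short) extends Color Refinement from vertices to pairs of vertices. It decides whether two graphs agree on three-variable counting logic or, equivalently, on all homomorphism counts from graphs of treewidth at most 2. Since Immerman and Lander (1990), the best bound for computing its stable coloring has been $O(n^3\log n)$, the cost of refining the set of all vertex triples.

In this paper, we give a randomized algorithm that computes the stable coloring in time $O(n^{2.99})$, for every graph and every binary relational structure on $n$ vertices. The analysis rests on an uncertainty principle: splitting off a sparse color class forces a change of large rank in the generated matrix algebra.

The same principle shows that WL stabilizes after $O(\sqrt n\log^{3/2}n)$ rounds on vertex-transitive graphs, whereas general graphs can require $\Omega(n)$ rounds.

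## 1 Introduction

**The Weisfeiler-Leman algorithm** [19] classifies the ordered pairs of vertices of a graph with vertex set $\Omega$. Initially, a pair is colored as a diagonal pair, an edge or a non-edge. Each round replaces the current coloring $\chi$ by

$$\chi'(u,v)=\bigl(\chi(u,v),\ \{\!\!\{(\chi(u,w),\chi(w,v)) : w\in\Omega\}\!\!\}\bigr).$$

The process stops when the partition into color classes no longer changes. The result is the *stable coloring*, known in algebraic combinatorics as the coherent closure. WL is the second level of a hierarchy whose first level is Color Refinement.

**Applications.** WL is a basic tool for isomorphism testing and for computing with coherent configurations [2]. It distinguishes two graphs exactly when some sentence of the counting logic $\mathsf C^3$ does [4, 13]. This in turn happens exactly when some graph of treewidth at most 2 has different numbers of homomorphisms into them [5, 8].

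**The cost of refinement.** Color Refinement takes time $O((n+m)\log n)$ on graphs with $n$ vertices and $m$ edges [3]. Scheidt and Schweikardt [17] extended this to Relational Color Refinement, which takes time $O(N\log N)$ on structures with $N$ tuples over a fixed signature. They proposed their method as a basis for higher-dimensional refinement, and Aivasiliotis et al. [1] carried out this proposal.

All these algorithms refine an explicitly listed set of tuples. For WL, that set consists of all $n^3$ triples, which gives the bound $O(n^3\log n)$ of Immerman and Lander [13]. A single round can be computed faster by matrix multiplication, but $\Omega(n)$ rounds may be needed [10]. To our knowledge, no bound $O(n^{3-\varepsilon})$ was known, even for randomized algorithms.

**Contributions.** We show that the cubic cost can be avoided.

**Theorem A.** *There is a randomized algorithm that, given a coloring of the pairs of an $n$-element set, computes the classes of the stable coloring of WL in time $O(n^{2.99})$, with error probability at most $1/n$.*

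**Theorem B.** *If the stable coloring gives all diagonal pairs the same color, then WL stabilizes after $O(\sqrt n\log^{3/2}n)$ rounds. In particular, this holds on vertex-transitive graphs.*

Theorem A has the following consequence.

**Corollary C.** *Equivalence of two $n$-vertex graphs in $\mathsf C^3$, and their homomorphism indistinguishability over graphs of treewidth at most 2, can be decided in randomized time $O(n^{2.99})$.*

The algorithm uses fast matrix multiplication. The argument gives a subcubic bound for every matrix multiplication exponent below $5/2$. We have not optimized the constant $2.99$.

The proof separates vertex color classes by size. Between large classes, the uncertainty principle shows that changes are infrequent, so we can afford matrix multiplication. Small classes may change in many consecutive rounds. For them, a dimension argument selects a sparse set of triples that suffices for refinement. The remaining products involve one very small class and two large ones. They have low rank, and we recover them from a few rows and columns.

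Section 2 fixes notation, and Section 3 describes what changes from one round to the next. Section 4 proves the uncertainty principle and Theorem B. Section 5 proves Theorem A and Corollary C. Section 6 lists open questions.

**Related work on rounds and algebras.** Lichter, Ponomarenko and Schweitzer [14] bounded the number of rounds by $O(n\log n)$, and Döring and Neuen [7] recently obtained $O(n)$. From [14] we take the idea of following the chain of matrix algebras generated by the colorings, and the observation that $O(\log n)$ rounds produce the generated algebra. We measure progress along this chain by rank and play it off against the shrinking of color classes. The resulting inequality is in the spirit of the uncertainty principles of Donoho and Stark [6] and Meshulam [15]. We also use Hopcroft's smaller-half technique [12] and Freivalds' test [9].

## 2 Preliminaries

**Basic notation.** Throughout, $\Omega$ is a set of $n$ vertices, and $n$ is sufficiently large. Logarithms have base 2, and $\tilde O$ hides factors polylogarithmic in $n$. We use a RAM with words of $O(\log n)$ bits.

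Matrices are indexed by $\Omega$. We write $M_{UV}$ for the $U\times V$ submatrix of $M$, padded with zeros where convenient. The operator norm is $\|M\|$, and $\langle M,N\rangle=\operatorname{tr}(M^*N)$. Recall that
$$|\langle M,N\rangle|\le\|M\|\cdot\|N\|\cdot\operatorname{rank}N .$$

We fix $\omega=19/8$, which exceeds the exponent of matrix multiplication [18]. By tiling, an $a\times b$ and a $b\times c$ matrix with $O(\log n)$-bit entries can be multiplied in time $\tilde O(abc\,m^{\omega-3})$, for any $m\le\min(a,b,c)$.

**Colorings.** A *coloring* $\chi$ is a partition of $\Omega\times\Omega$ into *classes*. We assume of the input that the diagonal is a union of classes and that transposes of classes are classes. The indicator matrix of a class $c$ is $A_c$. The complex span of these matrices is $\mathcal P(\chi)$.

A coloring is *regular* if the following hold.

1. The diagonal is a union of classes. The corresponding vertex sets are called *fibers*.
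2. The transpose of a class is a class.
3. Every class lies in $U\times V$ for some fibers $U,V$ and has the same number of pairs in each row $u\in U$.

A pair $(U,V)$ of fibers is a *block*, and we identify it with $U\times V$. Each class $c$ of the block meets all its rows and columns. Hence the block has at most $\min(|U|,|V|)$ classes, and
$$|c|\ge\max(|U|,|V|),\qquad \|A_c\|=|c|/\sqrt{|U||V|}.\tag{1}$$

A regular coloring is *coherent* if $\mathcal P(\chi)$ is closed under multiplication. A round of WL splits the classes by the values of all products $A_aA_b$. The stable coloring is the coarsest coherent refinement of the input.

**Randomness.** A *random number* is a uniform integer in $[1,n^c]$, for a sufficiently large constant $c$. A *random matrix* of $\chi$ assigns an independent random number to each class.

Let $X,Y$ be independent random matrices, and let $U,S,V$ be unions of fibers. By the Schwartz–Zippel lemma, with high probability $X_{US}Y_{SV}$ separates any two pairs that are separated by some $A_aA_b$ with $a\subseteq U\times S$ and $b\subseteq S\times V$.

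Some random numbers will be reused. They affect the course of the algorithm only through tests of whether a polynomial of constant degree in them vanishes. Consider the run in which each test instead reports whether its polynomial is identically zero. This run does not depend on the reused numbers, so the actual run agrees with it with high probability. There are polynomially many random experiments, and we assume from now on that none of them errs.

**Color Refinement with insertions.** A partition of the nodes of a directed, edge-labeled graph is *equitable* if nodes of the same class have equally many neighbors for each label, direction and class.

**Fact 2.1.** *Suppose that a graph with a node partition undergoes two kinds of operations:*

- *inserting a class of new nodes, together with edges leaving them;*
- *splitting all classes by the values of a function, given by the list of its nonzero values.*

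*The coarsest equitable refinement can be restored after every operation in total time $\tilde O(M+\Lambda)$. Here $M$ is the final size of the graph and $\Lambda$ is the total length of the lists. Classes carry names, a largest part of a split class keeps its name, and each node is renamed $O(\log M)$ times.*

This is the usual smaller-half algorithm [3, 12, 16], whose analysis uses only that classes shrink. A prescribed split is handled like any other split. Inserted nodes are first split by the classes of their out-neighbors, and the resulting classes are put on the worklist.

## 3 Refinement in Rounds

**Naive approaches.** Computing each round by matrix multiplication can cost $n^{\omega+1}$. Updating the products after each recolored pair costs $n$ per pair and $\tilde O(n^3)$ in total. We work between these extremes and treat blocks as the units of change.

**Refinement sequences.** A *refinement sequence* consists of regular colorings $\chi_0,\chi_1,\ldots$ whose spans $\mathcal P_t=\mathcal P(\chi_t)$ satisfy
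$$\mathcal P_t\mathcal P_t\subseteq\mathcal P_{t+1}.$$
Since $I\in\mathcal P_t$, each coloring refines its predecessor. Fix such a sequence.

For $t\ge1$ and a fiber $U$ of $\chi_t$, let $U^-$ be the fiber of $\chi_{t-1}$ that contains $U$. We call $U$ *new* if $|U|\le|U^-|/2$.

A block $(U,V)$ of $\chi_t$ is *dirty* if $t=0$, if $U$ or $V$ is new, or if two of its classes lie in the same class of $\chi_{t-1}$. Otherwise it is *clean*. On a clean block, every matrix of $\mathcal P_t$ agrees with a matrix of $\mathcal P_{t-1}$.

The first lemma says that only dirty blocks require work.

**Lemma 3.1.** *Let $\chi'$ be a regular refinement of $\chi_t$. Suppose that $A_aA_b\in\mathcal P(\chi')$ for all classes $a,b$ of $\chi_t$ such that $a$ lies in a dirty block. Then $\mathcal P_t\mathcal P_t\subseteq\mathcal P(\chi')$.*

*Proof.* Let $a\subseteq U\times W$ and $b\subseteq W\times V$. If one of these blocks is dirty, apply the assumption to $A_aA_b$ or to its transpose. Otherwise, let $a^-,b^-$ be the classes of $\chi_{t-1}$ containing $a,b$. Then
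$$A_aA_b=(A_{a^-}A_{b^-})_{UV}-\sum_F (A_{a^-})_{UF}(A_{b^-})_{FV},$$
where $F$ ranges over the fibers of $\chi_t$ inside $W^-\setminus W$. The first term lies in $\mathcal P_t$. Every such $F$ is new, so $(U,F)$ is dirty, and the remaining terms lie in $\mathcal P(\chi')$. ∎

The next lemma says that a block with many classes cannot lose just a few vertices.

**Lemma 3.2.** *Let $(U,V)$ be a block of $\chi_t$ with $(U,V)\ne(U^-,V^-)$. Then $\chi_{t-1}$ has at most $|U^-\setminus U|+|V^-\setminus V|$ classes in $U^-\times V^-$.*

*Proof.* By symmetry, assume that there is an $f\in U^-\setminus U$. Its fiber $F$ in $\chi_t$ lies in $U^-\setminus U$. Every class in question meets row $f$. At most $|V^-\setminus V|$ of them meet it outside $V$. Each of the others contains a class of $\chi_t$ in $F\times V$, and there are at most $|F|$ such classes. ∎

**Halving.** A pair is *halved* in round $t\ge1$ if its class in $\chi_t$ has at most half the size of its class in $\chi_{t-1}$. All pairs count as halved in round 0. Each pair is halved $O(\log n)$ times. Let $\delta_t(U,V)$ be the fraction of the block $(U,V)$ that is halved in round $t$.

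**Lemma 3.3.**

(a) *If $(U,V)$ is dirty, then either $\delta_t(U,V)=1$, or the block has two classes $g\ne h$ within one class of $\chi_{t-1}$ such that $|g|\le\delta_t(U,V)\,|U||V|$. In both cases, $\delta_t(U,V)\ge1/\min(|U|,|V|)$.*

(b) *Fix $(u,v)$, and let $(U_t,V_t)$ be the block of $\chi_t$ containing it. Then $\sum_t\delta_t(U_t,V_t)=O(\log^2n)$.*

*Proof.* (a) If $t=0$ or one of the fibers is new, then all pairs of the block are halved, by regularity of $\chi_{t-1}$ in the latter case. Otherwise, take two classes with $|g|\le|h|$ within one old class. All pairs of $g$ are halved. The last claim follows from (1).

(b) The pair $(\lfloor\log|U_t|\rfloor,\lfloor\log|V_t|\rfloor)$ divides the rounds into $O(\log n)$ intervals on which it is constant. Within an interval, all blocks lie in the first one and have at least a quarter of its size. Hence each interval contributes $O(\log n)$. ∎

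## 4 Connection to Matrix Algebras

This section proves Theorem B and the bounds on dirty blocks needed for Theorem A.

Let $\mathcal A$ be an algebra of complex $m\times m$ matrices that contains the identity and is closed under conjugate transposition. We call it a *∗-algebra*. Up to a unitary change of basis,
$$\mathcal A=\bigoplus_j \mathbb C^{d_j\times d_j}\otimes I_{\mu_j},\qquad \sum_jd_j\mu_j=m .$$
We define the potential
$$\Phi(\mathcal A)=\sum_j d_j\mu_j\log(d_j/\mu_j).$$
Note that $|\Phi(\mathcal A)|\le m\log m$.

**Lemma 4.1.** *Let $\mathcal A\subseteq\mathcal A'$ be ∗-algebras. Then $\Phi(\mathcal A)\le\Phi(\mathcal A')$. For every $M\in\mathcal A'$ there is an $N\in\mathcal A$ with*
$$\|N\|\le\|M\|\qquad\text{and}\qquad\operatorname{rank}(M-N)\le2\bigl(\Phi(\mathcal A')-\Phi(\mathcal A)\bigr).$$

*Proof.* Write $\mathbb C^m=\bigoplus_kH'_k\otimes\mathbb C^{\mu'_k}$, where the $H'_k$ are the irreducible $\mathcal A'$-modules and $d'_k=\dim H'_k$. Decompose each $H'_k$ orthogonally into irreducible $\mathcal A$-modules. A summand $H$ of type $j$ gives a *piece* $H\otimes\mathbb C^{\mu'_k}$ of dimension $d_j\mu'_k$.

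The numbers $d_j$ of the pieces belonging to $k$ sum to $d'_k$. The numbers $\mu'_k$ of the pieces of type $j$ sum to $\mu_j$. Therefore
$$\Phi(\mathcal A')-\Phi(\mathcal A)=\sum_{\text{pieces}}d_j\mu'_k\left(\log\frac{d'_k}{d_j}+\log\frac{\mu_j}{\mu'_k}\right),$$
and all the logarithms are nonnegative.

Call a piece *good* if $d_j>d'_k/2$ and $\mu'_k>\mu_j/2$. The other pieces have total dimension at most $\Phi(\mathcal A')-\Phi(\mathcal A)$. Distinct good pieces have distinct $j$ and distinct $k$.

Let $\Pi$ be the orthogonal projection onto the sum of the good pieces. Since their indices $k$ are distinct, $\Pi M\Pi$ maps each good piece to itself. It acts there as $M_j\otimes I$ for some $M_j$ with $\|M_j\|\le\|M\|$.

Let $N\in\mathcal A$ act as $M_j$ on the modules of type $j$, and as zero on types without a good piece. This is well defined because the good pieces have distinct types. Then $\|N\|\le\|M\|$ and $\Pi(M-N)\Pi=0$. Hence $\operatorname{rank}(M-N)\le2\operatorname{rank}(I-\Pi)$. ∎

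We apply this lemma to subsets of the vertices. For $Z\subseteq\Omega$, let $\mathcal A_t(Z)$ be the ∗-algebra on $\mathbb C^Z$ generated by the matrices $A_c$, where $c\subseteq Z\times Z$ is a class of $\chi_t$. For $t<0$, let it consist of the scalar matrices. These algebras increase with $t$.

Put $\ell=\lceil2\log n\rceil$. A generated algebra is spanned by products of at most $n^2$ generators, and each round doubles the length of the available products. Thus, for $t\ge0$,
$$\mathcal A_t(Z)\subseteq\mathbb C I_Z+\mathcal P_{t+\ell}.\tag{2}$$
Define
$$r_t(Z)=\Phi(\mathcal A_t(Z))-\Phi(\mathcal A_{t-1-\ell}(Z)).$$
These numbers are nonnegative, and by telescoping,
$$\sum_{t\ge0}r_t(Z)=O(|Z|\log^2n).\tag{3}$$

**Lemma 4.2 (Uncertainty principle).** *If $(U,V)$ is a dirty block of $\chi_t$ and $U\cup V\subseteq Z$, then*
$$\delta_t(U,V)\ge\frac1{1+8r_t(Z)}.$$

*Proof.* We may assume that $\delta_t(U,V)<1$. Take $g,h$ from Lemma 3.3(a), and put
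$$T=A_g/|g|-A_h/|h| .$$
By (1), $\|T\|\le2/\sqrt{|U||V|}$.

Lemma 4.1 gives an $N\in\mathcal A_{t-1-\ell}(Z)$ with $\|N\|\le\|A_g\|$ and $\operatorname{rank}(A_g-N)\le2r_t(Z)$. By (2), $N$ agrees on $U\times V$ with a matrix of $\mathcal P_{t-1}$. So $N$ is constant on $g\cup h$, and $\langle T,N\rangle=0$. Consequently,
$$1=\langle T,A_g-N\rangle\le\frac2{\sqrt{|U||V|}}\cdot\frac{2|g|}{\sqrt{|U||V|}}\cdot2r_t(Z)\le8\,r_t(Z)\,\delta_t(U,V).\qquad∎$$

**Corollary 4.3.** *Every pair $(u,v)$ lies in a dirty block in at most $O(\sqrt n\log^2n)$ rounds.*

*Proof.* Let $D$ be the number of these rounds. Summing over them, Cauchy–Schwarz gives
$$D^2\le\Bigl(\sum\delta_t\Bigr)\Bigl(\sum1/\delta_t\Bigr).$$
The first factor is $O(\log^2n)$ by Lemma 3.3(b). The second is at most $D+O(n\log^2n)$, by Lemma 4.2 and (3) with $Z=\Omega$. ∎

*Proof of Theorem B.* Every coloring produced by WL is coarser than a coherent coloring with one fiber, so it is regular. These colorings therefore form a refinement sequence. Its only block $(\Omega,\Omega)$ is dirty in every round before stabilization. Here $\sum_t\delta_t=O(\log n)$, since each pair is halved $O(\log n)$ times. The preceding calculation now gives $D^2=O(\log n)\cdot(D+n\log^2n)$. ∎

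## 5 Implementing WL in $O(n^{2.99})$

This section proves Theorem A. We set
$$B=\lceil n^{0.1}\rceil,\qquad K=B^2,\qquad s=\lceil n^{0.32}\rceil .$$
A fiber is *small* if it has at most $s$ vertices, and *large* otherwise. A small fiber is *tiny* if it has fewer than $B$ vertices.

A regular coloring $\chi$ is *settled* if $A_aA_b\in\mathcal P(\chi)$ whenever $a\subseteq U\times W$, $b\subseteq W\times V$, and at least two entries of the triple of fibers $(U,W,V)$ are small. The first ingredient of the proof maintains this property.

**Lemma 5.1.** *There is a data structure that receives an initial coloring and then a sequence of matrices, each given by its nonzero entries. After each matrix, it holds the coarsest settled refinement of the initial coloring on whose classes all matrices received so far are constant. Its total running time is $\tilde O(n^2s^2+ns^6+\Lambda)$, where $\Lambda$ is the number of entries received. Classes are named as in Fact 2.1.*

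Let $\chi_0$ be the coarsest settled refinement of the input. Let $\chi_{t+1}$ be the coarsest settled refinement of the result of one WL round on $\chi_t$. This is a refinement sequence, and it depends only on the input.

We compute $\chi_{t+1}$ from $\chi_t$ in three steps. In each product, $X$ and $Y$ are fresh random matrices of $\chi_t$.

1. **Wide blocks.** For a large fiber $W$, let $S_t(W)$ be the union of all fibers $U$ with $B\le|U|\le|W|$ for which $(U,W)$ is dirty. If $S=S_t(W)$ is nonempty, compute $X_{SW}Y_{W\Omega}$ and $X_{WS}Y_{S\Omega}$.

2. **Narrow blocks.** For a large fiber $W$, let $\mathcal F_t(W)$ be the set of tiny fibers $F$ for which $(F,W)$ is dirty. If it is nonempty, then for every large fiber $V$ compute $X_{WF}Y_{FV}$ and $Y_{VW}X_{WF}$ for all $F\in\mathcal F_t(W)$. Alternatively, compute these two products with $F$ replaced by the union of $\mathcal F_t(W)$.

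3. **Settling.** Pass all the products to the data structure of Lemma 5.1.

It suffices to compute a product up to adding a matrix of $\mathcal P_t$, since this does not change the splits it causes. The other two ingredients bound the cost of Steps 1 and 2, including the number of entries they output.

**Lemma 5.2.** *Over all rounds, Step 1 takes time $\tilde O(n^3B^{\omega-5/2})$.*

**Lemma 5.3.** *Over all rounds, Step 2 can be performed in time $\tilde O(n^3B^3/s+n^3BK^{\omega-3})$.*

We first derive the main results from these three lemmas.

*Proof of Theorem A.* We check that the three steps produce $\chi_{t+1}$. Every product they use lies in the span of $\mathcal P_t\mathcal P_t$, so they do not split too much.

For the converse, consider classes $a\subseteq U\times W$ and $b\subseteq W\times V$ with $(U,W)$ dirty. If two of $U,W,V$ are small, then $A_aA_b\in\mathcal P_t$ because $\chi_t$ is settled. Otherwise, at least one of $U,W$ is large. If neither is tiny, Step 1 accounts for $A_aA_b$. If one is tiny, then the other one and $V$ are large, and Step 2 accounts for $A_aA_b$ or its transpose. By Lemma 3.1, the result is $\chi_{t+1}$.

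We stop when $\chi_{t+1}=\chi_t$. Then $\chi_t$ is coherent. Every coherent coloring is settled, so by induction the stable coloring refines all $\chi_t$. Hence the output is the stable coloring.

The steps also need some bookkeeping. We log all $\tilde O(n^2)$ renamings of pairs. At cost $\tilde O(1)$ per renaming, we maintain:

- the tables of $\chi_t$ and $\chi_{t-1}$, the fibers, and the sets $U^-\setminus U$ for fibers $U$ that are not new;
- a list of the pairs of each class, from which we can sample;
- the row sums $\sum_{v:(u,v)\in c}\rho_v$, for one fixed vector $\rho$ of random numbers.

The parts of every split class can be read off the log. This yields the blocks that contain two such parts. In addition, each of the at most $2n$ new fibers makes $O(n)$ blocks dirty. So all dirty blocks are listed in total time $\tilde O(n^2)$.

Altogether, the running time is
$$\tilde O\bigl(n^2s^2+ns^6+n^3B^{-1/8}+n^3B^3/s+n^3B^{-1/4}\bigr).$$
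The five exponents of $n$ are $2.64$, $2.92$, $2.9875$, $2.98$ and $2.975$. We abort if this time bound is exceeded. ∎

*Proof of Corollary C.* Run the algorithm on the disjoint union of the graphs, with a separate initial color for pairs that have one vertex in each graph. As is well known, WL fails to distinguish the graphs exactly when some fiber of the result meets both. Now apply [4, 13] and [5, 8]. ∎

### 5.1 Small Fibers

*Proof of Lemma 5.1.* We run Color Refinement on the pairs together with a sparse, growing set of triples.

**Cells and links.** Start with one node for each pair $(u,v)$, with labeled edges to $(u,u)$ and $(v,u)$. If the diagonal is a union of classes, the equitable partitions of this graph are exactly the regular colorings. We maintain an equitable partition by Fact 2.1, and treat each received matrix as a split. Write $\mathcal P$ for the span of the current coloring of pairs, and $\mathcal P_{UV}$ for its matrices supported on $U\times V$.

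Whenever a small fiber is not contained in a *cell*, we declare it a new cell. Cells are numbered in order of creation and never change, although they may later consist of several fibers.

To *link* cells $C$ and $C'$, insert a node for each $(x,y,z)\in C\times C'\times\Omega$, with labeled edges to $(x,y)$, $(y,z)$ and $(x,z)$. Each cell is linked to itself when it is created. For linked cells, in either order, equitability gives
$$\mathcal P_{CC'}\,\mathcal P\subseteq\mathcal P\qquad\text{and}\qquad\mathcal P_{C\Omega}\,\mathcal P_{\Omega C'}\subseteq\mathcal P.\tag{4}$$

Links never cause too much splitting. Indeed, consider a settled refinement of the initial coloring on whose classes the received matrices are constant. Color each triple node by its link and by the classes of its three pairs. Inductively, cells are unions of small fibers of this refinement, so the resulting partition is equitable. It therefore refines ours.

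**Choosing the links.** Let $D_C\subseteq\mathbb C^C$ be spanned by the columns of all matrices in $\mathcal P_{CP}$, where $P$ ranges over the earlier cells linked to $C$. This space only grows. Let $\pi_C$ be the orthogonal projection of $\mathbb C^C$ onto $D_C^\perp$.

Distinct cells $C,C'$ *conflict* if
$$\pi_C\,\mathcal P_{C\Omega}\,\mathcal P_{\Omega C'}\,\pi_{C'}\ne0 .$$
As long as there is a conflict, we link two conflicting cells, restore equitability, and create cells as needed. If $C$ is the later of the two cells, then the product witnessing the conflict now lies in $\mathcal P_{CC'}$. Its columns are not all in the old $D_C$, so $\dim D_C$ increases. Hence there are at most $2n$ links in total, including self-links.

**Without conflicts, the coloring is settled.** It suffices to prove (4) for all pairs of cells, because transposition then gives the remaining case in the definition.

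The matrix $G=\sum_P\sum_{a\subseteq C\times P}A_aA_a^{\mathsf T}$, with $P$ as above, is symmetric and has range $D_C$. The projection onto its range is a polynomial in $G$ without constant term. By (4) for linked cells,
$$I_C-\pi_C\in\sum_P\mathcal P_{CP}\mathcal P_{PC}\subseteq\mathcal P_{CC}.\tag{5}$$

We use induction on the sum of the numbers of $C$ and $C'$. The case $C=C'$ holds by the self-link. Otherwise, let $M=AA'$ with $A\in\mathcal P_{C\Omega}$ and $A'\in\mathcal P_{\Omega C'}$. Since $\pi_CM\pi_{C'}=0$,
$$M=(I_C-\pi_C)AA'+\pi_CAA'(I_{C'}-\pi_{C'}).$$
Substitute (5), and apply (4) to linked cells and to pairs covered by the induction hypothesis. This gives
$$M\in\sum_P\mathcal P_{CP}\mathcal P_{PC'}+\sum_{P'}\mathcal P_{CP'}\mathcal P_{P'C'},$$
where $P$ and $P'$ range over the earlier cells linked to $C$ and $C'$, respectively.

Each factor on the right belongs to a linked pair or to a pair covered by the induction hypothesis. So left multiplication by each factor preserves $\mathcal P$, and therefore $M\mathcal P\subseteq\mathcal P$. Multiplying by $I$ gives the second part of (4). Taking $A'=I_{C'}$ gives the first.

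**Finding conflicts.** Give each class name $c$ a random number $w(c)$. Keep an integer basis of $D_C^\perp$ with $\tilde O(s)$-bit entries. Also keep a random combination $y_C$ of this basis, redrawn whenever $D_C$ grows. Define $x_C\in\mathbb Z^\Omega$ by
$$x_C(z)=\sum_{u\in C}y_C(u)\,w(\chi(u,z)),$$
where $\chi(u,z)$ is the current name of the class of $(u,z)$. For $C\ne C'$,
$$\langle x_C,x_{C'}\rangle=\sum_{a\subseteq C\times\Omega}\ \sum_{b\subseteq C'\times\Omega}w(a)w(b)\;y_C^{\mathsf T}A_aA_b^{\mathsf T}y_{C'} .$$
This is a nonzero polynomial in the random numbers exactly when $C$ and $C'$ conflict. Different unordered pairs of cells contribute different monomials.

Place the cells at the leaves of a balanced binary tree. Each node stores the sum of the vectors $x_C$ below it. Each inner node also stores the inner product of the sums at its two children. A conflict exists exactly when one of these inner products is nonzero. Descending in the two subtrees then finds a conflicting pair with $O(\log n)$ further inner products.

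**Running time.** There are $O(n^2s^2)$ triple nodes, so Fact 2.1 costs $\tilde O(n^2s^2+\Lambda)$.

Renaming a pair changes one coordinate of at most one $x_C$, which affects $O(\log n)$ tree nodes. Whole vectors are recomputed at most $2n$ times, and there are at most $n$ searches. All of this takes time $\tilde O(n^2s^2)$.

For each link, the partition of $C\times C'$ changes at most $s^2$ times. After each change, we test the columns of its class matrices against the basis of $D_C^\perp$, in time $\tilde O(s^4)$. If a column lies outside $D_C$, we add it, recompute the basis in time $\tilde O(s^4)$, and test again. At most $n$ columns are ever added. This contributes $\tilde O(ns^6)$. ∎

### 5.2 Wide Blocks

*Proof of Lemma 5.2.* Processing $W$ in round $t$ costs $\tilde O\bigl(n|W|\,\varphi(|S_t(W)|)\bigr)$, where
$$\varphi(\sigma)=\sigma\min(\sigma,|W|)^{\omega-3}.$$
Since $\varphi(\sigma)/\sigma$ is nonincreasing, $\varphi$ is subadditive. In the analysis we may therefore cut $S_t(W)$ into parts.

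The fibers of all rounds form a laminar family. Order $\Omega$ so that all of them are intervals. A *window of scale $j$* is the set of positions in $(i2^j,(i+2)2^j]$, for an integer $i\ge0$. Each fiber of size at most $2^j$ lies in such a window.

Let $2^{j-1}<|W|\le2^j$. Assign $W$ to a window $J$ of scale $j$ that contains it, and do the same for each fiber in $S_t(W)$. Let $S$ be the union of the fibers of $S_t(W)$ assigned to a window $J'$, and suppose that $\sigma=|S|>0$. Then $B\le\sigma\le4|W|$, and so
$$\varphi(\sigma)=O(\sigma^{\omega-2})=O(B^{\omega-5/2}\sqrt\sigma).$$

Put $r=r_t(J\cup J')$, and let $h$ be the number of pairs in $S\times W$ that are halved in round $t$. Lemma 4.2 gives $h\ge\sigma|W|/(1+8r)$. By the inequality of arithmetic and geometric means,
$$\sqrt\sigma\le2\sqrt\sigma-1\le\frac\sigma{1+8r}+8r\le\frac h{2^{j-1}}+8r .$$

Fix $j$, $J$ and $J'$, and sum this over all $t$ and $W$. The values $h$ sum to $O(4^j\log n)$, because they count halvings in $J'\times J$. In each round, at most four fibers $W$ are assigned to $J$. So by (3), the values $r$ sum to $O(2^j\log^2n)$.

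Thus $\sum\sqrt\sigma=\tilde O(2^j)$, and the cost assigned to $(j,J,J')$ is $\tilde O(n4^jB^{\omega-5/2})$. There are $O(n^2/4^j)$ pairs of windows at each of the $O(\log n)$ scales. ∎

### 5.3 Narrow Blocks

A block $(W,V)$ of $\chi_t$ is *calm* if $(W,V)$ and $(W,W)$ are clean and
$$|W^-\setminus W|\le K,\qquad|V^-\setminus V|\le K .$$
It *stays calm* if it contains a calm block of $\chi_{t+1}$. If $(W,V)$ has either property, so does $(W,W)$.

For calm blocks, we compute the products of Step 2 without reading the whole block. The algorithm cannot know whether a block stays calm, so the next two procedures are allowed to give up. Whenever they return an answer, it is correct.

**Lemma 5.4.** *Let $(W,V)$ be calm, with $W$ and $V$ large. Let $L=PQ^{\mathsf T}\in\mathcal P_{t+1}$ be supported on $W\times V$, where the given integer matrices $P,Q$ have fewer than $B$ columns and $O(\log n)$-bit entries.*

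*In time $\tilde O(B^3(|W|+|V|))$, we can either give up or find the class values of a matrix $N\in\mathcal P_t$ supported on $W\times V$, together with at most $2K$ rows and $2K$ columns outside which $L=N$. If $(W,V)$ stays calm, we do not give up.*

*Proof.* Scan one row to list the classes of the block. An entry of $L$ can be evaluated in time $O(B)$.

*Case 1: The block has at most $2K$ classes.* For each class, let $N$ take the most frequent value of $L$ among $O(\log n)$ randomly sampled pairs of that class. Put $R=L-N$. We compute $R\rho$ from $P$, $Q$ and the stored row sums.

While $R\rho\ne0$, take the first row with a nonzero result, and scan it for its first nonzero entry. Set the row and the column of that entry to zero in $R$, and update $R\rho$. Give up if more than $2K$ iterations are needed.

If we reach $R\rho=0$, then $R=0$, so the deleted rows and columns are as required. Each iteration takes time $O(B(|W|+|V|))$.

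Suppose that the block contains a calm block $(W',V')$ of $\chi_{t+1}$. For each class $c$, the matrix $L$ is constant on $c\cap(W'\times V')$. By regularity, this is at least a fraction $1-2K/s\ge3/4$ of $c$. Hence the sampled value is this constant, and $R$ vanishes on $W'\times V'$.

The entries selected by the loop lie in distinct rows and distinct columns. Each lies in a row of $W\setminus W'$ or in a column of $V\setminus V'$. So there are at most $2K$ of them.

*Case 2: The block has more than $2K$ classes.* Read the class values of $N$ from one row of $L$. Choose at most $B$ vertices of $V$ whose rows in $Q$ span the row space of $Q$. Compare $N$ with $L$ on the corresponding columns, and on $O(B^2\log n)$ random rows. If they agree, return $N$ with no exceptional rows or columns. Otherwise give up.

To find the spanning vertices, test the rows of $Q$ against an integer basis of the orthogonal complement of those already chosen. This takes time $\tilde O(B^3|V|+B^5)$. As $B^2\le s$, the whole procedure meets the time bound.

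We show that agreement implies $N=L$. Since the block is calm and has more than $2K$ classes, Lemma 3.2 gives $W=W^-$ and $V=V^-$. Thus the classes of $W\times W$ and of $W\times V$ are classes of $\chi_{t-1}$. It follows that $NN^{\mathsf T}$ and all its positive powers lie in $\mathcal P_t$.

The orthogonal projection $\Pi$ onto the column space of $N$ therefore lies in $\mathcal P_t$. Its diagonal is constant on $W$, with value $k/|W|$, where $k=\operatorname{rank}N$.

Suppose that the rows of $N$ indexed by $W_0\subseteq W$ span a space of dimension $j<k$. Then $\Pi_{W_0W_0}$ has rank at most $j$ and norm at most 1. Taking its trace gives
$$\frac{|W_0|}{|W|}\le\frac jk\le\frac j{j+1}.$$
So while the sampled rows of $N$ have rank $j<\min(k,B)$, the next sample increases the rank with probability at least $1/B$. The whole sample therefore has rank at least $\min(k,B)$.

The sampled rows are also rows of $L$, whose rank is below $B$. Hence they span the row space of $N$. Every row of $N-L$ thus has the form $Qp$ for some vector $p$. It vanishes at the chosen spanning vertices, so it is zero.

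Finally, suppose that the block stays calm. By Lemma 3.2, applied to round $t+1$, neither fiber loses a vertex. The block is clean in that round, so $L\in\mathcal P_t$ and the comparison succeeds. ∎

**Lemma 5.5.** *Let $(W,V)$ be calm, with $W$ and $V$ large, and let $F$ be tiny. Let $X,Y\in\mathcal P_t$ have $O(\log n)$-bit integer entries. In time $\tilde O(B^3(|W|+|V|))$, we can either give up or compute $Y_{VW}X_{WF}$. If $(W,V)$ stays calm, we do not give up.*

*Proof.* Put $P=X_{WF}$, and write $P_w$ for its row at $w$. Apply Lemma 5.4 to the block $(W,W)$ and the matrix $PP^{\mathsf T}\in\mathcal P_{t+1}$. If that procedure gives up, so do we. Otherwise, we obtain $N\in\mathcal P_t$ and $W^*\subseteq W$ such that $|W\setminus W^*|\le4K$ and
$$N(w,u)=\langle P_w,P_u\rangle\qquad\text{for }w,u\in W^*.$$
The set $D=W^-\setminus W^*$ has at most $5K$ vertices.

The blocks $(V,W)$ and $(W,W)$ are clean. Hence $Y_{VW}$ and $N$ extend to matrices $\tilde Y,\tilde N\in\mathcal P_{t-1}$, supported on $V^-\times W^-$ and $W^-\times W^-$. We give the value zero to old classes that miss the current blocks. The product $H=\tilde Y\tilde N$ lies in $\mathcal P_t$.

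Put $y_v=\sum_{w\in W^*}Y(v,w)P_w$. For $v\in V$ and $u\in W^*$,
$$H(v,u)=\langle y_v,P_u\rangle+\sum_{w\in D}\tilde Y(v,w)\tilde N(w,u).\tag{6}$$

Choose any $v_0\in V$ and compute $y_{v_0}$ directly. Compute $H(v_0,u)$ by (6) for $u\in W^*$, and by direct summation for $u\in W\setminus W^*$. This takes time $\tilde O(K|W|)$. Row $v_0$ meets every class of $V\times W$, so we now know all entries of $H$ on that block by table lookup.

Choose fewer than $B$ vertices $u_i\in W^*$ such that the $P_{u_i}$ form a basis of the span of $\{P_w:w\in W^*\}$. For each $v\in V$, equation (6) gives all the values $\langle y_v,P_{u_i}\rangle$ in time $\tilde O(BK)$.

Since $y_v$ lies in that span, these values determine it. We recover it by multiplying with one precomputed rational matrix, which has at most $B^2$ entries of $\tilde O(B)$ bits. Adding $\sum_{w\in W\setminus W^*}Y(v,w)P_w$ gives row $v$ of the desired product. The cost per row is $\tilde O(B^3)$. ∎

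*Proof of Lemma 5.3.* Consider a round $t$ and large fibers $W,V$ with $\mathcal F_t(W)\ne\emptyset$. If $(W,V)$ is calm, then for each $F\in\mathcal F_t(W)$ we apply Lemma 5.4 to $L=X_{WF}Y_{FV}$, and Lemma 5.5 to $Y_{VW}X_{WF}$. In the first case we output $L-N$, which is supported on the exceptional rows and columns.

If the block is not calm, or if some call gives up, we *fall back* to the alternative in Step 2. Let $f_t(W)$ be the total size of the fibers in $\mathcal F_t(W)$. Using tiles of size $K\times K$, falling back costs
$$\tilde O\bigl(|W||V|\,K^{\omega-2}\,(1+f_t(W)/K)\bigr).$$

Distribute all these costs evenly over the pairs of $W\times V$. Fix a pair $(u,v)$, and let $W_t$ be the fiber of $u$ in $\chi_t$. The following sums range over the rounds in which $W_t$ is large.

By Lemma 3.3(a), each $F\in\mathcal F_t(W_t)$ satisfies $1\le\sum_{x\in F}\delta_t(F,W_t)$. Apply Lemma 3.3(b) to each pair $(x,u)$. This gives
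$$\sum_t|\mathcal F_t(W_t)|=\tilde O(n),\qquad\text{and hence}\qquad\sum_tf_t(W_t)=\tilde O(nB).$$

Each call of Lemma 5.4 or 5.5 charges $\tilde O(B^3/s)$ to $(u,v)$. Together, these calls charge $\tilde O(nB^3/s)$.

If we fall back in round $t$, then the block containing $(u,v)$ fails to be calm in round $t$ or in round $t+1$. Whenever that block is not calm, either $(u,v)$ or $(u,u)$ lies in a dirty block, or the fiber of $u$ or $v$ loses more than $K$ vertices. The first event occurs $\tilde O(\sqrt n)$ times by Corollary 4.3. The second occurs at most $2n/K$ times.

Since $K\le\sqrt n$, falling back charges
$$\tilde O\bigl(K^{\omega-2}(n/K+nB/K)\bigr)=\tilde O(nBK^{\omega-3})$$
to $(u,v)$. Summing over the $n^2$ pairs proves the lemma. ∎

## 6 Final Remarks

We showed that the stable coloring of WL can be computed in randomized time $O(n^{2.99})$ (Theorem A). We also showed that it is reached after $\tilde O(\sqrt n)$ rounds if it has a single fiber (Theorem B). In that case, multiplying random matrices in every round already gives time $\tilde O(n^{\omega+1/2})\subseteq O(n^{2.88})$.

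Several questions remain open.

1. Can the stable coloring be computed as fast as a matrix product, up to polylogarithmic factors?

2. Is there a deterministic subcubic algorithm? We use randomness both to combine many products into one and to verify identities between matrices.

3. Is the exponent $1/2$ in Theorem B optimal?

4. Can the $O(n^{k+1}\log n)$ bound for $k$-dimensional WL, or the bound for its relational version [1], be improved by a polynomial factor in higher dimensions? Our proof uses that a round of 2-dimensional WL is a matrix product, and it does not cover $k\ge3$.
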